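\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\defnword}[1]{\textbf{#1}}
\newcommand{\Int}{\mathbb{Z}}
\newcommand{\Rat}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bSK}{\mathbf{SK}}
\newcommand{\bCH}{\mathbf{CH}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\kb}{\overline{k}}
\newcommand{\Art}{\mathrm{Art}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\TC}{TC}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
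\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{introrem}{Remark}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{construction}[subsubsection]{Construction}
\newtheorem{notation}[subsubsection]{Notation}

\begin{document}

\title[$1$-cycles on rationally connected threefolds]{A functor of Benoist--Wittenberg and the moduli of $1$-cycles on rationally connected threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the sheaf of codimension two cycle classes, defined by Benoist and Wittenberg through algebraic $K$-theory, is represented by a smooth group scheme for every smooth projective separably rationally connected threefold over an arbitrary field. They had proved this for geometrically rational threefolds. The identity component is an abelian variety, and it becomes Murre's algebraic representative over the algebraic closure. The intermediate Jacobian and its torsors thus acquire a functor of points on all schemes, and are defined over the ground field even when it is imperfect.

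The proof rests on two results about $K_0$ of the threefold with coefficients in a local ring. Over a henselian base, every class is pulled back from a smooth parameter space. Across a square-zero extension, the deformations of a class are governed by a single Hodge cohomology group. The first is shown using combs, and the second using topological cyclic homology.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this article we construct an analogue of the Picard scheme for cycles of codimension two on a rationally connected threefold. To pose the problem, one has to say what a family of cycle classes is when the base is singular or non-reduced. Benoist and Wittenberg~\cite{BW} did this by replacing Chow groups with $K$-theory, as follows.

Let $X$ be a smooth projective threefold over a field $k$. Write $\bK_X$ for the fppf sheafification of the functor $R\mapsto K_0(X_R)$ on $k$-algebras, and set
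\[
\bSK_X=\ker\bigl(\bK_X\xrightarrow{(\rk,\det)}\Int\times\Pic_{X/k}\bigr).
\]
The sheaf $\bCH^2_X$ of \defnword{codimension two cycle classes} is the quotient of $\bSK_X$ by the subsheaf generated by the classes $[\OO_x]$ of sections $x\in X(R)$.\footnote{For the threefolds considered here this subsheaf is a copy of $\Int$, so that we recover the definition in~\cite{BW}; see \S\ref{subsec:descent}.} Our main result is:

\begin{introthm}\label{introthm:main}
Let $X$ be a smooth projective separably rationally connected threefold over a field $k$. Then $\bK_X$ and $\bCH^2_X$ are represented by smooth commutative group schemes over $k$. They have the same identity component $\bJ_X$, and this is an abelian variety.
\end{introthm}

In characteristic $0$ the hypothesis is just rational connectedness, so the theorem applies to all smooth Fano threefolds. The group scheme that it provides has the expected relationship with Chow groups.

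\begin{introthm}\label{introthm:cycles}
Let $X$ be as in Theorem~\ref{introthm:main}.
\begin{enumerate}
\item The map $-c_2$ induces an isomorphism $\bCH^2_X(\kb)\simeq\CH^2(X_{\kb})$, which carries $\bJ_X(\kb)$ onto the group $A^2(X_{\kb})$ of algebraically trivial classes.
\item If $T$ is a smooth $k$-variety and $Z\in\CH^2(X\times T)$, then $t\mapsto Z_t$ is induced by a unique $k$-morphism $T\to\bCH^2_X$.
\item There are a curve $C$ over $\kb$ and a class in $K_0(C\times X_{\kb})$ that induces a smooth surjection from the Jacobian of $C$ onto $\bJ_{X,\kb}$.
\item The abelian variety $\bJ_{X,\kb}$ is the algebraic representative of $A^2(X_{\kb})$ in the sense of Murre.
\end{enumerate}
\end{introthm}

\begin{introrem}
The closest earlier work that we know of is the following.
\begin{itemize}
\item Over an algebraically closed field, Murre~\cite{Murre} attached to any smooth projective variety an abelian variety that is universal for regular homomorphisms on $A^2$. Achter, Casalaina-Martin and Vial descended it to perfect fields~\cite{ACMV1}, and later recast the theory in terms of functors on smooth schemes~\cite{ACMV2}. These are universal properties for maps \emph{out of} the group of cycles, and they do not describe a functor of points.
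\item The infinitesimal theory of codimension two cycles goes back to Bloch~\cite{Bloch} in characteristic $0$ and to Stienstra~\cite{Stienstra} in characteristic $p$.
\item When $X_{\kb}$ is \emph{rational}, the representability of $\bCH^2_X$ is due to Benoist and Wittenberg~\cite[Theorem 3.1]{BW}. They dominate $X_{\kb}$ by an iterated blow-up of $\PP^3$ along smooth centers, which exhibits the functor as a direct factor of one built from Picard schemes of curves. This is not available for an irrational threefold, such as a smooth cubic or quartic. To our knowledge, representability for general rationally connected threefolds was open even over $\mathbb{C}$.
\item Voisin~\cite{Voisin2} showed that the intermediate Jacobian of a complex rationally connected threefold is the Albanese variety of a surface parameterizing $1$-cycles. Koll\'ar and Tian~\cite{KT} realized algebraic equivalences of $1$-cycles by deformations of stable maps. Like us, these authors improve the deformation theory of a curve by attaching other curves to it.
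\end{itemize}
\end{introrem}

\begin{introrem}
Some sheafification is necessary. Voisin~\cite{Voisin1} has found unirational complex threefolds whose intermediate Jacobian carries no universal cycle. By assertion (3) of Theorem~\ref{introthm:cycles}, a universal class always exists \'etale locally on $\bJ_{X,\kb}$.
\end{introrem}

\begin{introrem}
Theorem~\ref{introthm:main} fails for inseparably unirational threefolds. Let $S$ be a unirational surface with non-reduced Picard scheme, for instance a supersingular Enriques surface in characteristic $2$. Set $X=S\times\PP^1$, and let $i:S\to X$ be a fiber over $\PP^1$. The maps $L\mapsto i_*([L]-[\OO_S])$ and $\det\circ\,\mathrm{pr}_{S,*}$ make $\Pic_{S/k}$ a retract of $\bCH^2_X$ as a sheaf of sets. So $\bCH^2_X$ is not a smooth scheme.
\end{introrem}

\subsection{Method of proof}

Suppose that $k$ is algebraically closed. A decomposition of the diagonal shows that multiplication by some integer $N\ge1$ on $\bK_X$ factors through $\bK_{C_0}$ for a curve $C_0$, and the latter sheaf is essentially a Picard scheme. This determines $\bK_X$ only up to $N$-torsion sheaves. Our task is to control these over singular and non-reduced bases.

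The first step removes the singularities of the base.

\begin{introthm}\label{introthm:lifting}
Let $X$ be as in Theorem~\ref{introthm:main}, with $k$ algebraically closed. Let $R$ be a henselian noetherian local $k$-algebra with residue field $k$. Then every class in $K_0(X_R)$ is the pullback of a class in $K_0(X\times M)$ along a map $\Spec R\to M$, for some smooth $k$-variety $M$.
\end{introthm}

Over a smooth base, a rigidity argument in the manner of Suslin~\cite{Suslin} shows that every class is fppf locally constant modulo $N$. It follows that $\bK_X$ is generated by constant classes and the Jacobian of $C_0$. In characteristic $0$, Theorem~\ref{introthm:main} follows quickly from this.

In characteristic $p$, we are left with a map from an abelian variety to $\bK_X$ whose kernel is a subsheaf of an infinitesimal group scheme. There is no formal reason for such a subsheaf to be a scheme. To deal with it, we compute the deformation theory of $K_0$.

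\begin{introthm}\label{introthm:deformation}
Let $Y$ be a smooth projective variety over a perfect field $k$ of characteristic $p$, such that $H^b(Y,\Omega^a_Y)=0$ whenever $b\ge a+2$. For every $k$-algebra $A'$ and every square-zero ideal $I\subset A'$, there is an isomorphism
\[
K_0(Y_{A'},I)\simeq\HH_{-1}(Y/k)\otimes_kI,
\]
functorial in the pair $(A',I)$.
\end{introthm}

Separably rationally connected threefolds satisfy this hypothesis, and for them $\HH_{-1}$ is $H^2(X,\Omega^1_X)$. By Theorem~\ref{introthm:lifting}, each first order deformation of a class comes from the Jacobian of some curve. By Theorem~\ref{introthm:deformation}, such deformations suffice to correct the error made in lifting a relation across a small extension. So, once the abelian variety has been chosen to receive a map from \emph{every} such Jacobian, the relations lift to all orders. As they also lie in a finite group scheme, they must vanish.

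\subsection{Further remarks on the proofs}

We work over a field throughout, and make no claim about families of threefolds over a more general base. The decomposition of the diagonal and the rigidity argument both produce auxiliary curves, and we do not know how to arrange for these to have good reduction.

\subsection{Structure of the paper}

\begin{itemize}
\item Section~\ref{sec:prelim} contains the vanishing of Hodge cohomology that we need, the case of curves, and the decomposition of the diagonal.
\item In Section~\ref{sec:lifting} we prove Theorem~\ref{introthm:lifting}, and use it to find generators for $\bK_X$.
\item Section~\ref{sec:deformation} is devoted to Theorem~\ref{introthm:deformation}. It is not needed in characteristic $0$.
\item In Section~\ref{sec:main} we determine the relations among the generators, and prove Theorems~\ref{introthm:main} and~\ref{introthm:cycles}.
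\end{itemize}

\section{Notation and other conventions}

\begin{enumerate}
\item Rings are commutative, and $\kb$ is an algebraic closure of the field $k$. For a $k$-scheme $Y$ and a $k$-algebra $R$, we set $Y_R=Y\times_k\Spec R$.

\item When $k$ is algebraically closed, a \defnword{curve} over $k$ without further qualification is smooth, projective and of pure dimension $1$. It may be disconnected. Its Jacobian is $J_C=\Pic^0_{C/k}$.

\item A map $g:\PP^1\to X$ to a smooth variety is \defnword{very free} if $g^*T_X$ is ample. A smooth projective geometrically connected $k$-variety $X$ is \defnword{separably rationally connected} if $X_{\kb}$ receives a very free map.

\item $K(Y)$ is the non-connective $K$-theory spectrum of~\cite{TT}. If $Y$ is quasi-projective over a ring, then $K_0(Y)$ is the Grothendieck group of vector bundles. If $Y$ is also regular and noetherian, it is that of coherent sheaves, and so restriction to an open subscheme is surjective. For an ideal $I\subset R$, we write $K(Y_R,I)$ for the fiber of $K(Y_R)\to K(Y_{R/I})$.

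\item A \defnword{sheaf} is an fppf sheaf on $k$-algebras, and $\underline{\Lambda}$ is the constant sheaf attached to a group $\Lambda$. For any smooth projective $Y$, we write $\bK_Y$ for the sheafification of $R\mapsto K_0(Y_R)$. This presheaf commutes with filtered colimits, and hence so does $\bK_Y$. We can therefore test injectivity and surjectivity of the maps below on algebras of finite type. If $k$ is algebraically closed, then $\bK_Y(k)=K_0(Y)$.

\item For smooth projective $Y$ and $Y'$, a class $\gamma\in K_0(Y\times Y')$ is a \defnword{correspondence} from $Y$ to $Y'$. It induces maps $\gamma_*:K_0(Y_R)\to K_0(Y'_R)$, functorial in $R$ and compatible with composition of correspondences.

\item $\Art_k$ is the category of Artin local $k$-algebras with residue field $k$. A \defnword{small extension} is a surjection in $\Art_k$ with one-dimensional kernel. For a group scheme $G$ over $k$ and $A\in\Art_k$, we set $\widehat{G}(A)=\ker(G(A)\to G(k))$.

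\item A spectrum is \defnword{$c$-connective} if its homotopy groups vanish in degrees less than $c$.
\end{enumerate}

\section{Curves and other preliminaries}\label{sec:prelim}

In this section and the next, $k$ is algebraically closed and $X$ is a smooth projective separably rationally connected threefold over $k$.

\subsection{Hodge cohomology}

\subsubsection{}\label{subsubsec:facts}
We will use the following known facts.
\begin{enumerate}
\item Every closed point of $X$ lies in the image of a very free map~\cite[IV.3.9]{Kollar}.
\item We have $\CH_0(X_{k'})=\Int$ for every algebraically closed extension $k'/k$, because any two points are joined by a chain of rational curves.
\item We have $H^0(X,\Omega^a_X)=0$ for $a>0$~\cite[IV.3.8]{Kollar}, and $H^1(X,\OO_X)=0$~\cite{Gounelas}. In particular, $\Pic_{X/k}$ is \'etale.
\item If $k$ has characteristic $p$, then $H^i(X,W\OO_X)\otimes\Rat=0$ for $i>0$. Indeed, this is the part of crystalline cohomology of slope less than $1$~\cite{Illusie}, which vanishes by (2) and a theorem of Esnault~\cite{Esnault}.
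\end{enumerate}

\begin{lemma}\label{lem:hodge}
Suppose that $k$ has characteristic $p$. Then $H^b(X,\Omega^a_X)=0$ whenever $b\ge a+2$.
\end{lemma}
\begin{proof}
The groups $H^3(X,\OO_X)$ and $H^3(X,\Omega^1_X)$ vanish by Serre duality. It remains to see that $h=\dim H^2(X,\OO_X)$ is zero.

Let $B_n\Omega^a\subset Z_n\Omega^a\subset\Omega^a_X$ be the sheaves defined by the iterated Cartier operator~\cite[0.2.2]{Illusie}. We have the standard exact sequences
\begin{gather*}
0\to B_n\Omega^1\to Z_n\Omega^1\to\Omega^1_X\to0,\qquad
0\to Z_{n+1}\Omega^1\to Z_n\Omega^1\to B_1\Omega^2\to0,\\
0\to W_n\OO_X\xrightarrow{F}W_n\OO_X\to B_n\Omega^1\to0.
\end{gather*}
Since $X$ has no global $1$-forms or $2$-forms, the first two give injections
\[
H^1(X,B_n\Omega^1)\hookrightarrow H^1(X,Z_n\Omega^1)\hookrightarrow H^1(X,\Omega^1_X).
\]
Set $c=\dim H^1(X,\Omega^1_X)$ and $M_n=H^2(X,W_n\OO_X)$. By the third sequence, the kernel of $F$ on $M_n$ has length at most $c$, and hence so does its cokernel.

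As $H^1(X,\OO_X)$ and $H^3(X,\OO_X)$ vanish, $M_n$ has length $nh$, the maps $M_{n+1}\to M_n$ are surjective, and the cokernel of $V$ on $M_n$ has length $h$. From $p=VF$ we find that $M_n/pM_n$ has length at most $c+h$ for all $n$. Therefore $H^2(X,W\OO_X)=\varprojlim_nM_n$ is finitely generated over $W(k)$. It is also torsion, so it has finite length. Since it surjects onto every $M_n$, we get $h=0$.
\end{proof}

\subsection{The case of curves}

The next lemma is Serre's splitting argument; compare~\cite[\S2]{BW}.

\begin{lemma}\label{lem:curves}
Let $R$ be a noetherian local $k$-algebra, and let $C\to\Spec R$ be smooth and projective with geometrically connected fibers of dimension $1$. Then
\[
(\rk,\det):K_0(C)\to\Int\times\Pic(C)
\]
is an isomorphism.
\end{lemma}
\begin{proof}
Surjectivity is clear. Let $E$ be a vector bundle of rank $r\ge1$. For all large $m$, the bundle $E(m)$ is globally generated. As the residue field is infinite, we can then find $r-1$ sections that are linearly independent at every point of the closed fiber. By properness they are independent everywhere, and so
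\[
[E]=(r-1)[\OO(-m)]+[(\det E)((r-1)m)].
\]
Thus two bundles with the same rank and determinant have the same class.
\end{proof}

\begin{construction}\label{const:phi}
Let $C$ be a curve over $k$. By Lemma~\ref{lem:curves}, we have $\bK_C\simeq\underline{\Int}^{\pi_0(C)}\times\Pic_{C/k}$. This is a smooth group scheme with identity component $J_C$, and it is generated by $J_C$ and the constant classes.

A \defnword{test pair} is a pair $(C,\gamma)$, where $C$ is a curve and $\gamma$ is a correspondence from $C$ to $X$. It gives a homomorphism of sheaves
\[
\phi_\gamma:J_C\to\bK_C\xrightarrow{\gamma_*}\bK_X.
\]
For $A\in\Art_k$, the points of $J_C(A)$ are line bundles on $C_A$. By the lemma, $\phi_\gamma$ lifts to a homomorphism
\[
\tilde\phi_\gamma:J_C(A)\to K_0(X_A),\qquad L\mapsto\gamma_*([L]-[\OO]),
\]
which is functorial in $A$. The disjoint union of two test pairs $(C,\gamma)$ and $(C',\gamma')$ is a test pair with Jacobian $J_C\times J_{C'}$, and we have $\tilde\phi_{\gamma\sqcup\gamma'}=\tilde\phi_\gamma+\tilde\phi_{\gamma'}$.
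\end{construction}

\subsection{Decomposition of the diagonal}

The following is a $K$-theoretic form of a result of Gorchinskiy and Guletski\u{\i}~\cite{GG}. We include the short argument.

\begin{proposition}\label{prop:diagonal}
There exist a test pair $(C_0,\gamma_0)$, a correspondence $\delta$ from $X$ to $C_0$, and an integer $N\ge1$, such that $\gamma_0\circ\delta=N[\OO_\Delta]$ in $K_0(X\times X)$.
\end{proposition}
\begin{proof}
By Grothendieck--Riemann--Roch, the isomorphisms
\[
K_0(Y\times Y')_\Rat\xrightarrow{\simeq}\CH^*(Y\times Y')_\Rat,\qquad\gamma\mapsto\mathrm{ch}(\gamma)\sqrt{\mathrm{td}(Y\times Y')}
\]
respect composition. We are free to clear denominators and to kill torsion. So it is enough to show that $\Delta$ factors through a curve as an ungraded Chow correspondence with rational coefficients. Correspondences with this property are closed under sums, and they include those that factor through a point.

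By~\cite[Proposition 1]{BS} and (2) of~\eqref{subsubsec:facts}, we can write $\Delta=X\times x+Z$, where $x\in X(k)$ and $Z$ is supported on $D\times X$ for a divisor $D\subset X$. Let $S$ be the disjoint union of projective resolutions of the components of $D$, and let $i:S\to X$ be the natural map. We can lift $Z$ to a rational cycle $Z'$ on $S\times X$, and then
\[
\Delta=X\times x+Z'\circ i^*,\qquad\Delta=x\times X+i_*\circ{}^tZ',
\]
the second identity being the transpose of the first. Composing the two expresses $\Delta$ as the sum of $Z'\circ(i^*\circ i_*)\circ{}^tZ'$ and of terms that factor through a point. Now $i^*\circ i_*=(i\times i)^*\Delta$ is a $1$-cycle on $S\times S$, and so it factors through the normalization of its support.
\end{proof}

\begin{notation}\label{not:N}
We fix such data $(C_0,\gamma_0,\delta,N)$, and set $J_0=J_{C_0}$. The composition
\[
\bK_X\xrightarrow{\delta_*}\bK_{C_0}\xrightarrow{\gamma_{0,*}}\bK_X
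\]
is multiplication by $N$. The characteristic of $k$ may divide $N$.
\end{notation}

\section{Lifting classes to smooth bases}\label{sec:lifting}

Here we prove Theorem~\ref{introthm:lifting}, and then draw the two consequences of it that are used later.

\subsection{Reduction to smooth curves}

Fix a henselian noetherian local $k$-algebra $R$ with residue field $k$.

\begin{definition}
A class in $K_0(X_R)$ is \defnword{liftable} if it has the form $f^*\beta$, where $M$ is a smooth affine $k$-variety, $\beta\in K_0(X\times M)$ and $f\in M(R)$.
\end{definition}

By taking products of parameter spaces, we see that the liftable classes form a subring. It contains the classes of all line bundles: as $\Pic_{X/k}$ is \'etale, these are pulled back from $X$. The essential case of the theorem is:

\begin{proposition}\label{prop:curve_liftable}
Let $\Gamma\subset X_R$ be a closed subscheme that is smooth of relative dimension $1$ over $R$. Then $[\OO_\Gamma]$ is liftable.
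\end{proposition}

The general case follows by considering degeneracy loci, as in~\cite{Kleiman}.

\begin{proof}[Proof of Theorem~\ref{introthm:lifting} assuming Proposition~\ref{prop:curve_liftable}]
Let $E$ be a vector bundle of rank $r\ge2$ on $X_R$, with closed fiber $E_0$. We must show that $[E]$ is liftable, and we may twist $E$ by a line bundle. So we can assume that all sections of $E_0$ lift to $E$, and that $H^0(X,E_0)\to E_0/\mathfrak{m}_x^2E_0$ is surjective for every $x\in X(k)$.

Consider the space of $1$-jets at $x$ of maps $\OO^{r-1}\to E_0$. The jets of corank at least $2$ form a locus that is empty or of codimension $6$. The jets of corank $1$ that are not transverse to the corank $1$ locus form a locus of codimension $4$. Since $\dim X=3$, a general map $\OO_X^{r-1}\to E_0$ has no jet of either kind.

Lift such a map to $s:\OO^{r-1}\to E$, and let $\Gamma$ be the zero scheme of $\wedge^{r-1}s$. Near each point of its closed fiber, $\Gamma$ is cut out by two functions with independent relative differentials. By properness, $s$ has corank at most $1$ everywhere, and $\Gamma$ is empty or smooth of relative dimension $1$. The sequence
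\[
0\to\OO^{r-1}\xrightarrow{s}E\to\det E\to\det E\vert_\Gamma\to0
\]
is exact, since it is locally the sum of a Koszul resolution and a split complex. Therefore
\[
[E]=r-1+[\det E]\cdot(1-[\OO_\Gamma]),
\]
and this is liftable.
\end{proof}

\subsection{Combs}

We now use the method of Graber--Harris--Starr~\cite{GHS} to kill the obstructions to deforming a curve. Let $\overline{\mathcal{M}}(X)$ be the stack of stable maps to $X$. It is algebraic and locally of finite type over $k$~\cite{BM}.

\begin{lemma}\label{lem:comb}
Let $\Gamma_0\subset X$ be a connected curve. There exist distinct points $x_1,\ldots,x_m\in\Gamma_0(k)$ and very free maps $g_j:\PP^1\to X$ with $g_j(0)=x_j$, with the following property. Let $D_0$ be the nodal curve obtained by attaching a copy of $\PP^1$ to $\Gamma_0$ at each $x_j$, and let $f:D_0\to X$ be the resulting map. Then $\overline{\mathcal{M}}(X)$ is smooth at $f$.
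\end{lemma}
\begin{proof}
Given $x\in X(k)$, choose a very free map $g$ with $g(0)=x$. We have $H^1(\PP^1,g^*T_X(-2))=0$. So the map $\Hom(\PP^1,X;0\mapsto x)\to T_xX$ given by the derivative at $0$ is smooth at $g$. In particular, a general vector in $T_xX$ is the derivative at $0$ of a very free map.

The space $V=H^0(\Gamma_0,\Omega^1_X\vert_{\Gamma_0}\otimes\omega_{\Gamma_0})$ is finite dimensional. We can therefore choose distinct points $x_j$ and very free maps $g_j$, with derivatives $v_j\in T_{x_j}X$, so that no non-zero $s\in V$ satisfies $\langle s(x_j),v_j\rangle=0$ for all $j$.

Deformations of the nodal curve $D_0$ are unobstructed. The obstruction to extending $f$ to a given deformation lies in $H^1(D_0,f^*T_X)$, and changing the deformation alters it through the map
\[
\Ext^1(\Omega^1_{D_0},\OO_{D_0})\to\Ext^1(f^*\Omega^1_X,\OO_{D_0})=H^1(D_0,f^*T_X).
\]
So it suffices to show that this map is surjective. By Serre duality, this amounts to the injectivity of
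\[
H^0(D_0,f^*\Omega^1_X\otimes\omega_{D_0})\to H^0(D_0,\Omega^1_{D_0}\otimes\omega_{D_0}).
\]

Let $s$ be in the kernel. It vanishes on each attached $\PP^1$, since $g_j^*\Omega^1_X(-1)$ has no sections. Hence its restriction to $\Gamma_0$ belongs to $V$. Write the complete local ring of $D_0$ at $x_j$ as $k[[u,w]]/(uw)$, with $\Gamma_0$ given by $w=0$. Then $s=u\theta\otimes e$, where $e$ generates $\omega_{D_0}$ and $\theta$ is a local section of $f^*\Omega^1_X$. Let $a\,du+b\,dw$ be the image of $\theta$ in $\Omega^1_{D_0}$, so that
\[
ua\,du+ub\,dw=0.
\]
Restricting to $\Gamma_0$ shows that $w$ divides $a$, and so $ua=0$. The element $u\,dw=-w\,du$ is non-zero, and is killed by the maximal ideal. It follows that $b$ vanishes at $x_j$. Up to a unit, this value is $\langle s(x_j),v_j\rangle$, with $s$ viewed in $V$. Since this holds for all $j$, we have $s=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:curve_liftable}]
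As $R$ is henselian, we can assume that the closed fiber $\Gamma_0$ is connected. Choose $x_j$ and $g_j$ as in Lemma~\ref{lem:comb}, and lift $x_j$ to $\tilde x_j\in\Gamma(R)$. Evaluation at $0$ is a smooth map $\Hom(\PP^1,X)\to X$ near $g_j$. So $g_j$ lifts to a map $\tilde g_j:\PP^1_R\to X_R$ with $\tilde g_j(0)=\tilde x_j$. Gluing gives a stable map $\tilde f:D\to X_R$ with closed fiber $f$, and in $K_0(X_R)$ we have
\[
[\OO_\Gamma]=[R\tilde f_*\OO_D]-\sum_j[R\tilde g_{j,*}\OO(-1)].
\]

By the lemma, $f$ lifts to a $k$-point of a smooth chart $M\to\overline{\mathcal{M}}(X)$, with $M$ smooth and affine over $k$. Since $R$ is henselian, $\tilde f$ lifts to an $R$-point of $M$. Let $\beta\in K_0(X\times M)$ be the derived pushforward of the structure sheaf of the universal curve. That curve is flat over $M$, so the pushforward commutes with base change, and $\beta$ pulls back to $[R\tilde f_*\OO_D]$. This class is therefore liftable. The same argument applies to $[R\tilde g_{j,*}\OO(-1)]$, because $\Hom(\PP^1,X)$ is smooth at $g_j$.
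\end{proof}

\subsection{Generation by Jacobians}

\begin{corollary}\label{cor:tangent}
Suppose that $\alpha\in K_0(X_{k[\epsilon]})$ restricts to $0$ in $K_0(X)$. Then $\alpha=\tilde\phi_\gamma(v)$ for some test pair $(C,\gamma)$ and some $v\in\widehat{J}_C(k[\epsilon])$.
\end{corollary}
\begin{proof}
By Theorem~\ref{introthm:lifting}, $\alpha$ is the pullback of a class $\beta\in K_0(X\times M)$ along a tangent vector to a smooth variety $M$. If this vector is zero, then so is $\alpha$. Otherwise it is a point $c\in C^\circ(k[\epsilon])$ of a smooth locally closed subvariety $C^\circ\subset M$ of dimension $1$. Let $C$ be the smooth compactification of $C^\circ$, and extend the restriction of $\beta$ to a class $\gamma$ on $C\times X$. If $c_0$ is the constant section with the same reduction as $c$, then Lemma~\ref{lem:curves} gives
\[
\alpha=\gamma_*([\OO_c]-[\OO_{c_0}])=\tilde\phi_\gamma(\OO(c-c_0)).\qedhere
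\]
\end{proof}

\begin{proposition}\label{prop:generation}
The map of sheaves $J_0\times\underline{K_0(X)}\to\bK_X$, given by $\phi_{\gamma_0}$ and the constant classes, is surjective.
\end{proposition}
\begin{proof}
Its image contains $\gamma_{0,*}\bK_{C_0}$, and hence contains $N\bK_X$. So it is enough to show that the sheaf
\[
\mathcal{Q}=\bK_X/\bigl(N\bK_X+\underline{K_0(X)}\bigr)
\]
is zero. Apply Theorem~\ref{introthm:lifting} to the henselizations of a finite type $k$-algebra at its closed points. This reduces us to showing that, for $M$ smooth, every $\beta\in K_0(X\times M)$ has trivial image in $\mathcal{Q}(M)$. We argue by induction on $\dim M$, the case of dimension $0$ being clear.

The question is local on $M$. By Artin's theorem on elementary fibrations~\cite[Exp.~XI, 3.3]{SGA4}, we can assume that $M$ is open in a scheme $\overline{M}$ that is smooth and projective over a smooth affine variety $M'$, with geometrically connected fibers of dimension $1$. The class $\beta$ extends to $X\times\overline{M}$, so we can take $M=\overline{M}$. After an \'etale base change, we can also assume that $\pi:M\to M'$ has a section $s$.

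For every algebra $B$ over $M'$, the class $\beta$ acts as a relative correspondence
\[
\beta_*:K_0(M\times_{M'}\Spec B)\to K_0(X_B),
\]
and this sends the class $[\OO_u]$ of a section $u$ to $u^*\beta$. By Lemma~\ref{lem:curves}, we obtain a homomorphism $\Pic^0_{M/M'}\to\bK_X$ of sheaves over $M'$ that sends $\OO(u-s)$ to $u^*\beta-s^*\beta$. Multiplication by $N$ on the abelian scheme $\Pic^0_{M/M'}$ is an fppf cover. So the induced map $\Pic^0_{M/M'}\to\mathcal{Q}$ is zero.

Taking $u$ to be the universal section, we find that $\beta$ and $\pi^*s^*\beta$ have the same image in $\mathcal{Q}(M)$. By induction, the image of $s^*\beta$ in $\mathcal{Q}(M')$ is zero.
\end{proof}

\section{Deformation theory for $K_0$}\label{sec:deformation}

In this section $k$ is perfect of characteristic $p$. We prove Theorem~\ref{introthm:deformation} by filtering topological cyclic homology, a technique that goes back to Brun~\cite{Brun}.

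\subsection{Recollections on cyclotomic spectra}

\subsubsection{}\label{subsubsec:tc}
We need the following results. All spectra to which we apply them are bounded below and $p$-complete.
\begin{enumerate}
\item For a cyclotomic spectrum $E$, the spectrum $\TC(E)$ is the fiber of $\varphi-\mathrm{can}:E^{hS^1}\to E^{tS^1}$, and the fiber of $\mathrm{can}$ is $\Sigma E_{hS^1}$~\cite{NS}. If $E$ is $c$-connective, then $\TC(E)$ is $(c-1)$-connective~\cite[\S2]{CMM}.
\item If $B$ is a ring with a multiplicative decreasing filtration indexed by $j\ge0$, then $\THH(B)$ inherits an $S^1$-equivariant filtration with associated graded $\THH(\gr B)$. The cyclotomic Frobenius refines to compatible maps
\[
\varphi:\Fil^j\THH(B)\to(\Fil^{pj}\THH(B))^{tC_p};
\]
see~\cite[Appendix A]{AMMN}.
\item For a nilpotent ideal in an $\mathbb{F}_p$-algebra, the cyclotomic trace identifies relative $K$-theory with relative $\TC$~\cite{DGM}.
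\end{enumerate}

\subsection{Square-zero extensions}

\begin{proof}[Proof of Theorem~\ref{introthm:deformation}]
Set $A=A'/I$, and filter $A'$ by the powers of $I$. Fix a finite affine open cover of $Y$. Apply (2) of~\eqref{subsubsec:tc} to the rings $\OO(U)\otimes_kA'$, for the intersections $U$ of members of the cover, and take the finite limit. This gives a filtration
\[
E^j=\THH(Y)\otimes_{\THH(k)}\Fil^j\THH(A')
\]
on $\THH(Y_{A'})$, with $E^0/E^1=\THH(Y_A)$. Each $E^j$ is a cyclotomic spectrum via the composition $E^j\to(E^{pj})^{tC_p}\to(E^j)^{tC_p}$. By (3) of~\eqref{subsubsec:tc} and Zariski descent~\cite{TT}, we have
\[
K(Y_{A'},I)\simeq\TC(E^1).
\]

We first estimate the connectivity of $E^j$. The spectrum $\THH(Y)$ is bounded below, and its base change along $\THH(k)\to k$ is $\HH(Y/k)$. The latter has a finite filtration with graded pieces $R\Gamma(Y,\Omega^a_Y)[a]$, so it is $(-1)$-connective by hypothesis. Therefore $\THH(Y)$ is $(-1)$-connective, and $\pi_{-1}\THH(Y)=\HH_{-1}(Y/k)$.

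In the cyclic bar construction for $A'$, the term in simplicial degree $q$ has $q+1$ tensor factors. Since $I^2=0$, its $j$-th filtered piece vanishes for $q<j-1$, and it is connective for all $q$. So $\Fil^j\THH(A')$ is $(j-1)$-connective, and $E^j$ is $(j-2)$-connective. Moreover, $\pi_0\gr^1\THH(A')$ is the degree $1$ part of $\pi_0\THH(A\oplus I)=A\oplus I$. Hence
\[
\pi_{-1}(E^1/E^2)=\HH_{-1}(Y/k)\otimes_kI.
\]

For $j\ge1$ we have $pj\ge j+1$, and so the Frobenius of $E^j/E^{j+1}$ is canonically null. By (1) of~\eqref{subsubsec:tc}, it follows that
\[
\TC(E^j/E^{j+1})\simeq\Sigma(E^j/E^{j+1})_{hS^1},
\]
which is $(j-1)$-connective. Also, $\TC(E^4)$ is $1$-connective, since $E^4$ is $2$-connective. Together, these show that $\TC(E^2)$ is $1$-connective. We conclude that
\[
K_0(Y_{A'},I)\simeq\pi_0\TC(E^1/E^2)\simeq\pi_{-1}(E^1/E^2)=\HH_{-1}(Y/k)\otimes_kI.
\]
Every step is functorial in $(A',I)$.
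\end{proof}

We will use the theorem in the following form.

\begin{corollary}\label{cor:small}
Let $Y$ be as in Theorem~\ref{introthm:deformation}. Let $A'\to A$ be a small extension in $\Art_k$, and let $\iota:k[\epsilon]\to A'$ send $\epsilon$ to a generator of its kernel $I$. Then $\iota$ induces a surjection
\[
\ker\bigl(K_0(Y_{k[\epsilon]})\to K_0(Y)\bigr)\to\ker\bigl(K_0(Y_{A'})\to K_0(Y_A)\bigr).
\]
\end{corollary}
\begin{proof}
The two kernels are the images of $K_0(Y_{k[\epsilon]},(\epsilon))$ and $K_0(Y_{A'},I)$. Since $\iota$ maps $(\epsilon)$ isomorphically onto $I$, the theorem shows that it identifies these relative groups.
\end{proof}

\section{The representability theorem}\label{sec:main}

We now return to a smooth projective separably rationally connected threefold $X$. Until \S\ref{subsec:descent}, the field $k$ is algebraically closed, and we use Notation~\ref{not:N}.

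\subsection{The abelian variety}

\begin{lemma}\label{lem:quotient}
Let $(C,\gamma)$ be a test pair. The kernel of $\phi_\gamma$ on $J_C(k)$ is the group of $k$-points of a reduced closed subgroup scheme $H_\gamma\subset J_C$. The map of sheaves $\phi_\gamma$ factors through the abelian variety $P_\gamma=J_C/H_\gamma$.
\end{lemma}
\begin{proof}
The composition $\delta_*\circ\phi_\gamma$ is a homomorphism of group schemes $J_C\to\bK_{C_0}$. Let $H'$ be its kernel, and let $B$ be the reduced identity component of $H'$. The restriction of $\phi_\gamma$ to $B$ is killed by $N$. Since $B$ is an abelian variety, multiplication by $N$ is surjective on it as a sheaf. So $\phi_\gamma$ vanishes on $B$.

The kernel of $\phi_\gamma$ on $k$-points therefore lies between $B(k)$ and $H'(k)$. It is the group of points of a finite union $H_\gamma$ of cosets of $B$, and $\phi_\gamma$ vanishes on each of them.
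\end{proof}

\begin{construction}\label{const:P}
The map $P_\gamma\to\bK_X$ is injective on $k$-points. Composing it with $\delta_*$ gives a homomorphism $\psi_\gamma:P_\gamma\to J_0$. The $k$-points of $\ker\psi_\gamma$ are killed by $N$, so this kernel is a finite group scheme.

Among the test pairs that contain $(C_0,\gamma_0)$ as a union of components, choose a pair $(C_1,\gamma_1)$ for which the order of this group scheme is minimal. Set $P=P_{\gamma_1}$ and $\psi=\psi_{\gamma_1}$, and write $\phi:P\to\bK_X$ for the induced map.
\end{construction}

\begin{lemma}\label{lem:universal}
For every test pair $(C,\gamma)$, there is a unique homomorphism $q_\gamma:J_C\to P$ such that $\phi_\gamma=\phi\circ q_\gamma$.
\end{lemma}
\begin{proof}
Uniqueness holds because $J_C$ is reduced and $\phi$ is injective on $k$-points. For existence, we can replace $\gamma$ with $\gamma_1\sqcup\gamma$. The inclusion $J_{C_1}\to J_C$ then carries the reduced group $H_{\gamma_1}$ into $H_\gamma$, and so induces a homomorphism $h:P\to P_\gamma$ over $\bK_X$. This is injective on $k$-points.

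It is also surjective on $k$-points. Indeed, $J_C(k)$ is divisible, and so
\[
\phi_\gamma(J_C(k))=N\phi_\gamma(J_C(k))\subset\phi_{\gamma_0}(J_0(k))\subset\phi(P(k)).
\]
Thus $h$ is an isogeny, and $\psi=\psi_\gamma\circ h$. By the minimality in Construction~\ref{const:P}, it has degree $1$.
\end{proof}

\subsection{Infinitesimal relations}

\begin{definition}
For $A\in\Art_k$, let $\mathcal{R}(A)\subset\widehat{P}(A)$ be the set of elements $q_\gamma(y)$, where $(C,\gamma)$ is any test pair and $y\in\widehat{J}_C(A)$ satisfies $\tilde\phi_\gamma(y)=0$ in $K_0(X_A)$.
\end{definition}

The vanishing here is required before sheafification. Elements of $\mathcal{R}(A)$ are killed by $\phi$, and hence by $\psi$. So $\mathcal{R}$ is a subfunctor of the infinitesimal group scheme $(\ker\psi)^0$.

\begin{proposition}\label{prop:relations}
We have $\mathcal{R}(A)=0$ for all $A\in\Art_k$.
\end{proposition}
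\begin{proof}
In characteristic $0$, the group scheme $(\ker\psi)^0$ is trivial. So assume that $k$ has characteristic $p$.

We claim that $\mathcal{R}(A')\to\mathcal{R}(A)$ is surjective for every small extension $A'\to A$. Let $q_\gamma(y)\in\mathcal{R}(A)$ be as in the definition, and lift $y$ to $y'\in\widehat{J}_C(A')$. The class $\tilde\phi_\gamma(y')\in K_0(X_{A'})$ vanishes over $A$. By Lemma~\ref{lem:hodge} and Corollary~\ref{cor:small}, it is the image under $\iota:k[\epsilon]\to A'$ of a class that vanishes over $k$. By Corollary~\ref{cor:tangent}, we therefore have
\[
\tilde\phi_\gamma(y')=\tilde\phi_{\gamma'}(\iota(v))
\]
for some test pair $(C',\gamma')$ and some $v\in\widehat{J}_{C'}(k[\epsilon])$. The point $(y',-\iota(v))$ is killed by $\tilde\phi_{\gamma\sqcup\gamma'}$, and so $q_\gamma(y')-q_{\gamma'}(\iota(v))$ belongs to $\mathcal{R}(A')$. As $\iota(v)$ reduces to $0$ over $A$, this element lifts $q_\gamma(y)$. This proves the claim.

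Now write $A$ as a quotient of $\Lambda=k[[t_1,\ldots,t_r]]$. By the claim, any $x\in\mathcal{R}(A)$ lifts to a compatible system of elements of $\mathcal{R}(\Lambda/\mathfrak{m}_\Lambda^n)$ for large $n$. This system is a $\Lambda$-point of $(\ker\psi)^0$. Since $\Lambda$ is reduced, the point is zero, and so $x=0$.
\end{proof}

\begin{theorem}\label{thm:closed}
The sheaf $\bK_X$ is represented by a smooth group scheme over $k$ with identity component $P$.
\end{theorem}
\begin{proof}
The subgroup $\phi(P(k))\subset K_0(X)$ is divisible, so it has a complement $\Xi$. By Proposition~\ref{prop:generation}, the map
\[
P\times\underline{\Xi}\to\bK_X
\]
is surjective. It is bijective on $k$-points, and we must show that it is injective.

A map from a $k$-scheme of finite type to $P\times\underline{\Xi}$ is zero if it is zero on every Artin local closed subscheme. So it suffices to consider a point of the kernel with values in some $A\in\Art_k$. Its reduction to $k$ is zero, which means that it is an element $x\in\widehat{P}(A)$ with $\phi(x)=0$.

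The map $q_{\gamma_1}:J_{C_1}\to P$ is smooth, because $H_{\gamma_1}$ is reduced. So we can lift $x$ to $y\in\widehat{J}_{C_1}(A)$. The class $\tilde\phi_{\gamma_1}(y)$ vanishes in $K_0(X_B)$ for some faithfully flat $A$-algebra $B$ of finite type. Let $\mathfrak{n}\subset B$ be a maximal ideal. The map $A\to B_{\mathfrak{n}}$ is injective and $A$ has finite length, so $A\to A_1=B/\mathfrak{n}^e$ is injective for large $e$. The image of $x$ in $\widehat{P}(A_1)$ belongs to $\mathcal{R}(A_1)$, and is zero by Proposition~\ref{prop:relations}. Hence $x=0$.
\end{proof}

\subsection{Arbitrary ground fields}\label{subsec:descent}

From now on, $k$ is any field.

\begin{proof}[Proof of Theorem~\ref{introthm:main}]
By Theorem~\ref{thm:closed}, the restriction of $\bK_X$ to $\kb$-algebras is represented by a smooth group scheme $G$ whose components are projective. This carries a descent datum relative to $\kb/k$. Since $\bK_X$ commutes with filtered colimits, it satisfies descent along $R\to R\otimes_k\kb$ for every $k$-algebra $R$. So $\bK_X$ is representable as soon as the descent datum is effective.

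Every $\kb$-point of $\bK_X$ is defined over a finite extension of $k$. Hence $\Aut(\kb/k)$ has finite orbits on the set of components of $G$. The union of the components in one orbit is a projective open subscheme. It is preserved by the descent datum, as every point of $\Spec(\kb\otimes_k\kb)$ comes from an automorphism of $\kb$. By finite presentation, this subscheme and its descent datum are defined over a finite extension of $k$. Descent of projective schemes along a finite field extension is effective~\cite[Exp.~VIII, 7.7]{SGA1}. Thus $\bK_X$ is a smooth group scheme over $k$, and its identity component $\bJ_X$ is an abelian variety.

Since $\Int\times\Pic_{X/k}$ is \'etale, $\bSK_X$ is an open and closed subgroup of $\bK_X$. The morphism $X\to\bSK_X$ given by $x\mapsto[\OO_x]$ is constant on $\kb$-points, as any two of them are joined by a chain of rational curves. Since $X$ is geometrically reduced, this morphism factors through a $k$-point $\nu$. The Euler characteristic is a homomorphism $\chi:\bSK_X\to\Int$ with $\chi(\nu)=1$. Therefore
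\[
\bCH^2_X=\bSK_X/\Int\nu\simeq\ker\chi
\]
is isomorphic to an open and closed subgroup of $\bK_X$.
\end{proof}

\subsection{Comparison with Chow groups}

\subsubsection{}
We recall Murre's definition~\cite{Murre}. Let $B$ be an abelian variety over $\kb$. A homomorphism $\rho:A^2(X_{\kb})\to B(\kb)$ is \defnword{regular} if the map $t\mapsto\rho(Z_t-Z_{t_0})$ is a morphism for every pointed smooth connected variety $(T,t_0)$ over $\kb$ and every $Z\in\CH^2(X_{\kb}\times T)$. The \defnword{algebraic representative} is the initial such pair $(B,\rho)$.

\begin{proof}[Proof of Theorem~\ref{introthm:cycles}]
Let $F^\bullet$ be the filtration of $K_0(X_{\kb})$ by codimension of support. We have $F^2=\bSK_X(\kb)$ and $F^3=\Int\nu$. The map $-c_2:F^2/F^3\to\CH^2(X_{\kb})$ is an isomorphism, inverse to $[Z]\mapsto[\OO_Z]$; see~\cite[Example 15.3.6]{Fulton}. This gives the isomorphism in (1).

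For (2), write $Z=\sum_in_i[Z_i]$. The class $\alpha=\sum_in_i[\OO_{Z_i}]\in K_0(X\times T)$ has trivial rank and determinant, and $-c_2(\alpha)=Z$. It defines a morphism $T\to\bCH^2_X$. This has the required effect on $\kb$-points, because Chern classes commute with pullback. It is unique since $T$ is geometrically reduced.

For the rest we can assume that $k=\kb$. Assertion (3) holds with the test pair $(C_1,\gamma_1)$ of Construction~\ref{const:P}. By (2), the group $A^2(X)$ is contained in $\bJ_X(k)$. Conversely, $\bJ_X(k)$ is generated by the elements $q_{\gamma_1}(c-c_0)$, where $c$ and $c_0$ lie in the same component $C$ of $C_1$. Such an element corresponds to $Z_c-Z_{c_0}$, where
\[
Z=-c_2\bigl(\gamma_1\vert_{C\times X}-\mathrm{pr}_X^*(\gamma_1\vert_{c_0\times X})\bigr)\in\CH^2(C\times X).
\]
So it is algebraically trivial, and this completes the proof of (1).

Finally, the identification $A^2(X)\simeq\bJ_X(k)$ is regular by (2). Let $\rho:A^2(X)\to B(k)$ be any regular homomorphism. Applying regularity to the cycles $Z$ above, we find that $c\mapsto\rho(q_{\gamma_1}(c-c_0))$ is a morphism on each component of $C_1$. By the Albanese property, $\rho\circ q_{\gamma_1}$ is induced by a homomorphism $J_{C_1}\to B$. This kills $H_{\gamma_1}(k)$, and so it kills the reduced group scheme $H_{\gamma_1}$. It therefore factors uniquely through $P=\bJ_X$, which proves (4).
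\end{proof}

\begin{thebibliography}{99}

\bibitem{ACMV1} J. Achter, S. Casalaina-Martin and C. Vial, \emph{On descending cohomology geometrically}, Compos. Math. 153 (2017).

\bibitem{ACMV2} J. Achter, S. Casalaina-Martin and C. Vial, \emph{A functorial approach to regular homomorphisms}, Algebr. Geom. 10 (2023).

\bibitem{AMMN} B. Antieau, A. Mathew, M. Morrow and T. Nikolaus, \emph{On the Beilinson fiber square}, Duke Math. J. 171 (2022).

\bibitem{SGA4} M. Artin, A. Grothendieck and J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas} (SGA 4), Tome 3, Lecture Notes in Math. 305, Springer, 1973.

\bibitem{BM} K. Behrend and Yu. Manin, \emph{Stacks of stable maps and Gromov--Witten invariants}, Duke Math. J. 85 (1996).

\bibitem{BW} O. Benoist and O. Wittenberg, \emph{Intermediate Jacobians and rationality over arbitrary fields}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) 56 (2023).

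\bibitem{Bloch} S. Bloch, \emph{$K_2$ of Artinian $\Rat$-algebras, with application to algebraic cycles}, Comm. Algebra 3 (1975).

\bibitem{BS} S. Bloch and V. Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. 105 (1983).

\bibitem{Brun} M. Brun, \emph{Filtered topological cyclic homology and relative $K$-theory of nilpotent ideals}, Algebr. Geom. Topol. 1 (2001).

\bibitem{CMM} D. Clausen, A. Mathew and M. Morrow, \emph{$K$-theory and topological cyclic homology of henselian pairs}, J. Amer. Math. Soc. 34 (2021).

\bibitem{DGM} B. Dundas, T. Goodwillie and R. McCarthy, \emph{The local structure of algebraic $K$-theory}, Springer, 2013.

\bibitem{Esnault} H. Esnault, \emph{Varieties over a finite field with trivial Chow group of $0$-cycles have a rational point}, Invent. Math. 151 (2003).

\bibitem{Fulton} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

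\bibitem{GG} S. Gorchinskiy and V. Guletski\u{\i}, \emph{Motives and representability of algebraic cycles on threefolds over a field}, J. Algebraic Geom. 21 (2012).

\bibitem{Gounelas} F. Gounelas, \emph{The first cohomology of separably rationally connected varieties}, C. R. Math. Acad. Sci. Paris 352 (2014).

\bibitem{GHS} T. Graber, J. Harris and J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003).

\bibitem{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental} (SGA 1), Lecture Notes in Math. 224, Springer, 1971.

\bibitem{Illusie} L. Illusie, \emph{Complexe de de Rham--Witt et cohomologie cristalline}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) 12 (1979).

\bibitem{Kleiman} S. Kleiman, \emph{Geometry on Grassmannians and applications to splitting bundles and smoothing cycles}, Publ. Math. IH\'ES 36 (1969).

\bibitem{Kollar} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

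\bibitem{KT} J. Koll\'ar and Z. Tian, \emph{Stable maps of curves and algebraic equivalence of $1$-cycles}, Duke Math. J. 174 (2025).

\bibitem{Murre} J. P. Murre, \emph{Applications of algebraic $K$-theory to the theory of algebraic cycles}, in Algebraic geometry, Sitges 1983, Lecture Notes in Math. 1124, Springer, 1985.

\bibitem{NS} T. Nikolaus and P. Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018).

\bibitem{Stienstra} J. Stienstra, \emph{Cartier--Dieudonn\'e theory for Chow groups}, J. Reine Angew. Math. 355 (1985).

\bibitem{Suslin} A. Suslin, \emph{On the $K$-theory of algebraically closed fields}, Invent. Math. 73 (1983).

\bibitem{TT} R. Thomason and T. Trobaugh, \emph{Higher algebraic $K$-theory of schemes and of derived categories}, in The Grothendieck Festschrift III, Birkh\"auser, 1990.

\bibitem{Voisin1} C. Voisin, \emph{Unirational threefolds with no universal codimension $2$ cycle}, Invent. Math. 201 (2015).

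\bibitem{Voisin2} C. Voisin, \emph{Geometric representability of $1$-cycles on rationally connected threefolds}, preprint, 2022.

\end{thebibliography}

\end{document}
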